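\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\pa{\partial}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\D{\mathsf D}
\def\e{\mathsf e}
\def\P{\mathcal P}
\def\F{\mathcal F}
\def\T{\mathcal T}
\def\E{\mathcal E}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.}

\begin{document}

\title{On the blow up set near a strongly anisotropic singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonnegative solutions of the energy subcritical heat equation $\pa_tu=\Delta u+u^p$ in $\R^N$, near a blow up point whose profile is nondegenerate in $l$ directions and constant in the remaining $k=N-l$. We prove that the blow up set is either locally a smooth $k$ dimensional manifold, or tangent to a proper algebraic cone of $\R^k$. For $k=1$ the point is therefore isolated or interior to a smooth arc of blow up points: convergent sequences, Cantor sets and arcs with an end point cannot occur. No symmetry and no information on the blow up set are assumed. The main step shows that a boundary layer which is wider than every power of $T-t$ does not shrink at all.
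\end{abstract}

\maketitle

\section{Introduction}

\subsection{ODE blow up and the blow up set}

Let $N\ge2$, $p>1$, $(N-2)p<N+2$, and fix a solution of
\begin{equation}\label{nlh}
\pa_tu=\Delta u+u^p,\qquad u(0)\in H^1\cap L^\infty(\R^N),\quad u(0)\ge0,
\end{equation}
which blows up at time $T$. Its blow up set $\Sigma$ consists of the points near which $u$ is unbounded as $t\to T$. It is compact \cite{GK}. We set
$$\tau=T-t,\quad s=-\log\tau,\quad w_a(s,Y)=\tau^{\frac1{p-1}}u(t,a+\sqrt\tau Y).$$

\noindent{\em Profiles}. If $a\in\Sigma$, then $w_a\to\kappa=(p-1)^{-\frac1{p-1}}$ locally uniformly \cite{GK}. By \cite{FL,V1,V2} there are two cases. Either the convergence is exponentially fast, and we say that $a$ has rank $0$. Or there are an integer $1\le l\le N$, the {\it rank} of $a$, and orthonormal coordinates $Y=(y,y')\in\R^l\times\R^{N-l}$ in which
\begin{gather}
w_a=\kappa-\frac{\kappa}{4ps}(|y|^2-2l)+o\Big(\frac1s\Big)\quad\text{in }L^2(e^{-|Y|^2/4}dY),\label{rank}\\
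\sup_{|Y|\le K\sqrt s}\Big|w_a-\kappa\Big(1+\frac{(p-1)|y|^2}{4ps}\Big)^{-\frac1{p-1}}\Big|\to0\quad\text{for all }K>0.\label{profile}
\end{gather}
Points of rank $N$ are isolated in $\Sigma$ \cite{V1}.

\medskip\noindent{\em The blow up set}. In one dimension, the zero number shows that blow up points are isolated \cite{CM}. In higher dimension $\Sigma$ can be a sphere \cite{GK}, and its $(N-1)$ dimensional measure is finite \cite{V3}. Zaag \cite{Z1} proved that $\Sigma$ is a $C^1$ manifold near a point of rank $l$, {\it provided} it is known to contain an $(N-l)$ dimensional continuum through that point. The regularity was raised to $C^2$ in \cite{Z2,GNZ}, and non isolated points of rank $0$ are studied in \cite{MZ3}. These results do not decide whether a non isolated point lies on a continuum. Even in the plane, they allow $\Sigma$ to be a convergent sequence, a Cantor set or a segment.

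\subsection{Anisotropic blow up and the free boundary}

A point of rank $1\le l\le N-1$ is strongly anisotropic in the sense of Merle, Rapha\"el and Szeftel \cite{MRS}: to leading order, the solution is a lower dimensional blow up solution which does not depend on a transversal variable $z$. For a nonconstant supercritical profile, \cite{MRS} constructs solutions of this kind in which the lower dimensional description holds in a boundary layer $|z|\lesssim\sqrt{\tau|\log\tau|}$. The layer is closed by a free boundary, so that the singularity forms at a point, and it is suggested there that excited modes produce other speeds.

This raises the converse question. Which free boundaries are possible, and what is the singular set when there is none? We answer it for the ODE profile.

\subsection{Statement of the result}

\begin{theorem}[Rigidity of anisotropic singularities]\label{main}
Let $0\in\Sigma$ have rank $1\le l\le N-1$. Let $k=N-l$, and let $(x,z)\in\R^l\times\R^k$ be the coordinates of \eqref{rank}. Then exactly one of the following holds.

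{\rm(i)} Near $0$, $\Sigma$ is the graph $\{x=\xi^*(z)\}$ of a $C^\infty$ function defined on a neighborhood of $0\in\R^k$, with $D\xi^*(0)=0$.

{\rm(ii)} There is a nonzero homogeneous polynomial $P$ on $\R^k$, of degree $m\ge3$, such that
$$|x|=o(|z|)\quad\text{and}\quad P(z)=o(|z|^m)\qquad\text{as }(x,z)\in\Sigma\text{ tends to }0.$$
\end{theorem}

\begin{corollary}[Structure of the blow up set]\label{cor}
{\rm1.} A point of rank $N-1$ is isolated in $\Sigma$, or has a neighborhood in which $\Sigma$ is a $C^\infty$ open arc.

{\rm2.} If $N=2$ and no point has rank $0$, then $\Sigma$ is a finite disjoint union of points and of $C^\infty$ closed curves.

{\rm3.} Alternative {\rm(i)} holds at $\mathcal H^{N-l}$ almost every point of rank $l$, for $1\le l\le N-1$.
\end{corollary}

\noindent{\it Comments on the result}

\medskip\noindent{\it 1. The free boundary}. In case (ii), $P(z)$ is the delay of the blow up time in the slice $z$, and it becomes visible at $|z|\sim\tau^{1/m}$. In case (i) there is no free boundary. The point of the theorem is that nothing lies in between: a delay such as $e^{-1/|z|}\sin^2(1/|z|)$ is impossible. It also follows that the manifolds of \cite{Z1,Z2,GNZ} are $C^\infty$.

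\medskip\noindent{\it 2. Strategy}. A delay which vanishes to infinite order is invisible to asymptotic expansions. Unique continuation does not apply either, since there is no exact solution to compare with. We estimate instead the Taylor coefficients in $z$ of the solution itself, up to an order $J$ which is a negative power of $\tau$. Their stable part is controlled from the past and their unstable part from the future. The Taylor polynomial is then an approximate solution with error $2^{-J}$, which keeps the neighboring slices alive until $s\sim J$. This is a three circles inequality for the life time of slices, and we iterate it along chains of polydiscs.

\medskip\noindent{\it 3. Origin of the tools}. Expanding in $z$ around a lower dimensional solution follows \cite{MRS}. Lemma \ref{cone} is a variant of the ODE lemmas of \cite{FK,MZ1}, and the passage from weighted to pointwise bounds in Lemma \ref{decay} is from \cite{V1}. Pointwise modulation conditions are used in \cite{HNW}. Holomorphic extensions are obtained by the parameter trick of \cite{An}.

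\medskip\noindent{\it 4. What is not proved}. We do not treat points of rank $0$, nor the nonconstant profiles of \cite{MRS}, and we do not prove that $\xi^*$ is analytic. The first item of Corollary \ref{cor} is the analogue for \eqref{nlh} of the isolation problem for neck singularities of the mean curvature flow, see \cite{CMP}.

\subsection*{Notations}
The three times $t,\tau,s$ always carry the same index. We write $w=w_0$, and $\Pi$ for the projection on $\R^l\times\{0\}$. For $z\in\mathbb C^k$, $|z|=\max|z_i|$, and $D(z_0,r)$ is the polydisc of radius $r$. A homogeneous polynomial in $z$ with values in a Banach space is normed by its supremum on $D(0,1)$; differentiating a polynomial of degree $j$ multiplies this norm by at most $j$. The function
$$\phi=\frac{u^{1-p}}{p-1}=\tau\Big(\frac w\kappa\Big)^{1-p}$$
solves
\begin{equation}\label{phi}
\pa_t\phi=\Delta\phi-\beta\frac{|\nabla\phi|^2}{\phi}-1,\qquad\beta=\frac p{p-1}.
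\end{equation}
In equations for complex valued functions, $|\nabla\phi|^2$ stands for $\nabla\phi\cdot\nabla\phi$. Throughout, $s$ is large.

\section{The solution near the central slice}

\subsection{Uniform bounds}

We use two results of Merle and Zaag \cite{MZ2,MZ1}. For $s$ large and all $a\in\R^N$,
\begin{gather}
\|w_a\|_{L^\infty}\le\kappa+\frac Cs,\qquad\|\nabla^iw_a\|_{L^\infty}\le Cs^{-i/2},\quad i=1,2,3,\label{MZa}\\
|\pa_tu-u^p|\le\tfrac14u^p+C.\label{MZb}
\end{gather}
Let $a\in\Sigma$. At $Y=0$ we have $\pa_sw_a=w_a^p-\frac{w_a}{p-1}+O(1/s)$ and $w_a\to\kappa$, hence $w_a(s,0)\ge\kappa-C/s$. The nonnegative function $\kappa+C/s-w_a$ is thus $O(1/s)$ at the origin and has Hessian $O(1/s)$. Therefore, uniformly in $a\in\Sigma$,
\begin{equation}\label{near}
|\nabla w_a(s,0)|\le\frac Cs,\qquad|w_a-\kappa|\le\frac{C\la Y\ra^2}s.
\end{equation}
In this section $\|\cdot\|$ is the norm of $L^2(e^{-|Y|^2/4}dY)$.

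\begin{lemma}[Invariant cones]\label{cone}
Let $\pa_sv=\Delta v-\frac12Y\cdot\nabla v+v+Vv$ with $|V|\le C\la Y\ra^2/s$. For $n\in\{0,1\}$, let $v_+$ be the projection of $v$ on polynomials of degree $\le n$, and $v_-=v-v_+$. There is $s_*$, depending only on $C$, with the following property.

{\rm(a)} If $\|v_-\|<\sqrt s\|v_+\|$ at some time $s'\ge s_*$, then $\|v_-\|/\|v_+\|\to0$ at a rate depending only on $s'$, and $\|v_+\|\gtrsim s^{-C}e^{(1-n/2)s}$.

{\rm(b)} Otherwise $\|v\|\lesssim s^Ce^{(1-n)s/2}$.
\end{lemma}

\begin{proof}
The linear operator has eigenvalue $1-j/2$ on Hermite polynomials of degree $j$, and $\||Y|v\|\lesssim\|v\|+\|\nabla v\|$. Hence $A=\|v_+\|$ and $B=\|v_-\|$ satisfy
$$A'\ge\Big(1-\frac n2-\frac Cs\Big)A-\frac CsB,\qquad B'\le\Big(\frac{1-n}2+\frac Cs\Big)B+\frac CsA.$$
The ratio $q=B/A$ obeys $q'\le-q/4+C/s$ as long as $q\le\sqrt s$, which gives (a). In case (b), $A\le B$ and we integrate the second inequality.
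\end{proof}

For $a\in\Sigma$, the difference $v=w_a-w$ solves such an equation by \eqref{near}, and it is bounded. Thus (a) fails for $n=1$:
\begin{equation}\label{twopoints}
\|(w_a-w)_+\|\le s^{-1/2}\|(w_a-w)_-\|\qquad\text{for all }a\in\Sigma,\ s\ge s_*.
\end{equation}

\subsection{Transversal decay}

\begin{lemma}[Decay of the transversal derivatives]\label{decay}
There is $\gamma_0>0$ such that $|\nabla_{y'}w|\le e^{-\gamma_0s}$ for $|Y|\le e^{\gamma_0s}$ and $s$ large.
\end{lemma}

\begin{proof}
For $e\in\R^N$, Lemma \ref{cone} applies to $v=e^{s/2}\pa_ew$, with
$$V=pw^{p-1}-\beta=-\frac{|y|^2-2l}{4s}+o\Big(\frac1s\Big)$$
in weighted $L^2$. Let $E$ be the space of $e$ such that $\|\pa_ew\|=O(e^{-s/3})$. By \eqref{rank}, $E\subset\ker\Pi$. Suppose that $\dim E<k$.

For unit vectors $e\perp E$, case (a) holds with $n=1$, and uniformly in $e$ by compactness. Case (a) with $n=0$ is excluded by \eqref{MZa}. Hence $\pa_ew=m_e(s)\cdot Y+o(|m_e|)$ with $m_e\ne0$, and projecting the equation gives
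$$m_e'=-\frac1s\Pi m_e+o\Big(\frac1s\Big)|m_e|,$$
uniformly in $e$. At a large time, $e\mapsto m_e$ is injective on $E^\perp$, which has dimension $>l$. So $\Pi m_e=0$ for some unit $e$. The cone $|\Pi m|\le|m-\Pi m|$ is forward invariant, and in it $|m_e|\ge s^{-o(1)}$. This contradicts the bound $|m_e|\le C/s$ given by \eqref{MZa}. Thus $E=\ker\Pi$.

Since $V$ is bounded, Mehler's formula gives
$$|\pa_ew(s,Y)|\le Ce^{C\sigma}\|\pa_ew(s-\sigma)\|\qquad\text{for }|Y|\le e^{\sigma/2},\ \sigma\ge1.$$
We take $\sigma=2\gamma_0s$ with $\gamma_0$ small.
\end{proof}

\subsection{The central slice}

Let $K=8\sqrt\beta$. For small $x\ne0$ define $t_x$ by $|x|^2=K^2\tau_xs_x$, and put $t_\star=\min(t,t_x)$. For $x=0$ put $t_\star=t$.

\begin{lemma}[Shape of the central slice]\label{central}
At time $t$, on the ball of center $(x,0)$ and radius $C\sqrt{\tau_\star}$, we have as $s_\star\to\infty$
$$\phi\asymp\tau_\star,\qquad\nabla^2\phi=\frac{\Pi+o(1)}{2\beta s_\star},\qquad|\nabla^i\phi|\le C_i\tau_\star^{1-i/2}s_\star^{-5/2}\quad(i\ge3).$$
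Moreover $\phi$ extends holomorphically to the complex ball of radius $c\sqrt{\tau_\star}$, where $|\phi|\lesssim\tau_\star$.
\end{lemma}

\begin{proof}
\step1{The case $t\le t_x$} On $|Y|\le8K\sqrt s$, by \eqref{profile} and \eqref{MZa}, the function $\varphi=\phi/\tau$ is bounded above and below and $|\nabla^i\varphi|\lesssim s^{-i/2}$ for $i\le3$. Interpolating with \eqref{profile} in the variable $Y/\sqrt s$ gives the Hessian. By \eqref{phi}, each component $\psi$ of $\nabla^3\varphi$ solves
$$\pa_s\psi=\Delta\psi-\Big(\frac Y2+O(s^{-1/2})\Big)\cdot\nabla\psi-\frac\psi2+O(s^{-5/2}).$$
The barrier $Cs^{-5/2}+e^{-(s-s_1)/2}+e^{|Y|^2/8-8K^2s}$ gives $|\psi|\lesssim s^{-5/2}$ on $|Y|\le4K\sqrt s$. Interior estimates give the higher derivatives.

\step2{The case $t>t_x$} On the ball of center $(x,0)$ and radius $|x|/2$ we have $4\tau_x\le\phi(t_x)\le C\tau_x$. By \eqref{MZb}, $|\pa_t\phi+1|\le1/2$ there, so $\phi\asymp\tau_x$ up to time $T$. Rescale so that $\tau_x=1$. The ball has radius $\asymp\sqrt{s_x}$, and all derivatives of $\phi$ are bounded in its interior.

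Apply the maximum principle to the equations of $\nabla\phi$, $\nabla^2\phi$ and $\nabla^3\phi$ in turn, each time on a smaller ball. The lateral boundary contributes $O(e^{-cs_x})$. The initial bounds $s_x^{-1/2}$, $s_x^{-1}$, $s_x^{-5/2}$ of step 1 persist, because the respective source terms are $0$, $O(s_x^{-2})$ and $O(s_x^{-5/2})$. Higher derivatives follow as before. Finally $|\pa_t\nabla^2\phi|\lesssim s_x^{-2}$, so the Hessian keeps its value to leading order.

In both cases, the last statement is the interior analyticity of solutions of \eqref{phi} which are bounded above and below \cite{Fr}.
\end{proof}

\section{The flow of slices}

\subsection{Renormalization}

We shall fix $\ep>0$ small, and then $\delta>0$ small. When $\phi(t,\cdot,z)$ is strictly convex on $|x|\le\delta/2$ and has a critical point $\xi(z,t)$ there, we set $\eta_i=\pa_{z_i}\xi$ and
$$\Phi(s,y,z)=\frac1\tau\phi(t,\xi+\sqrt\tau y,z),\qquad y\in\Omega_s=\{y\in\R^l:\ |y|\le\delta/\sqrt\tau\}.$$
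Let $\D=\sqrt\tau\nabla_z$, $G=I+\sum\eta_i\otimes\eta_i$ and $b=\nabla^2\Phi(0)$, where now $\nabla=\nabla_y$. Then $\nabla\Phi(0)=0$, and \eqref{phi} becomes
\begin{equation}\label{slice}
\pa_s\Phi=-\tfrac12y\cdot\nabla\Phi+\Phi-1+\vartheta\cdot\nabla\Phi+\E_0+\E_1,\qquad\pa_s\xi=\sqrt\tau\,\vartheta,
\end{equation}
where
\begin{align*}
\E_0&=G:\nabla^2\Phi-\beta\frac{G\nabla\Phi\cdot\nabla\Phi}\Phi,\\
\E_1&=\sum_i\Big[\D_i^2\Phi-2\eta_i\cdot\nabla\D_i\Phi-\D_i\eta_i\cdot\nabla\Phi-\beta\frac{(\D_i\Phi)^2-2\D_i\Phi\,\eta_i\cdot\nabla\Phi}\Phi\Big].
\end{align*}
The condition $\nabla\Phi(0)=0$ gives $\vartheta=\vartheta_0+\vartheta_1$ with $\vartheta_j=-b^{-1}\nabla\E_j(0)$. It also shows that $\vartheta_1$ is linear in $(\D\Phi,\D\eta)$ and does not involve $\D^2\Phi$.

By Lemma \ref{central}, there is $0<\delta'<\delta/10$ such that, up to time $T$, $\phi$ is holomorphic and bounded on the complex $2\delta'$ neighborhood of $\{\delta/4\le|x|\le2\delta,\ z=0\}$. We call this set the {\it lateral zone}.

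Let $L=s-\log\max(1,|y|^2)$. Let $\mathcal X_s$ be the space of complex triples $U=(f,\Xi,\eta)$, where $f$ is a function on $\Omega_s$ with $\nabla f(0)=0$, $\Xi\in\mathbb C^N$ and $\eta\in\mathbb C^{l\times k}$. Its norm is
$$\|U\|=s^{1/2}|f(0)|+\|L\nabla^2f\|_{L^\infty}+s^{9/4}\|\nabla^3f\|_{C^{5/2}}+\frac{|\Xi|}{\delta'}+|\eta|.$$
The {\it slice} at $z$ is $X(s,z)=(\Phi,(\xi,z),\eta)$, and $\bar X(s)=X(s,0)$ is the central slice. By \eqref{near} and Lemmas \ref{decay} and \ref{central}, $\bar X$ is defined, $\bar\xi=O(\sqrt\tau)$, $\bar\eta$ is exponentially small in $s$, and for $\delta$ small
\begin{equation}\label{bar}
\bar\Phi(0)=1+O(1/s),\qquad|2\beta L\nabla^2\bar\Phi-I|\le\ep,\qquad\|\nabla^3\bar\Phi\|_{C^3}\lesssim s^{-5/2}.
\end{equation}

Let $z_0\in\R^k$. We say that $X$ is {\it $r$-regular at $(z_0,s)$} if $X(s,\cdot)$ is defined at the real points of $D(z_0,r)$, and extends to a holomorphic map from $D(z_0,r)$ to the ball $\|U-\bar X(s)\|\le\ep$. We then write $X_j(s)$ for its homogeneous Taylor components at $z_0$, so that
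\begin{equation}\label{cauchy}
\|X_j(s)\|\le\ep r^{-j},\qquad j\ge1.
\end{equation}

\subsection{Linear and nonlinear estimates}

For a function $U(s)=(f,\Xi,\eta)$, define $\P U$ by its six components
\begin{align*}
\P_1U&=s^{3/4}(\pa_s-1)f(0),&&\\
\P_2U&=\pa_s\big(s^2\nabla^2f(0)\big),&&\\
\P_3U&=s^{9/4}\big(\pa_s-\Delta+\tfrac12y\cdot\nabla+\tfrac12\big)\nabla^3f&&\text{in }C^{1/2}(\Omega_s),\\
\P_4U&=s^{17/8}\big(\pa_s+\tfrac12y\cdot\nabla\big)\nabla^2f&&\text{in }L^\infty(|y|\ge s),\\
\P_5U&=s^2\pa_s(\Xi/\delta',\eta),&&\\
\P_6U&=s^{9/4}\nabla^3f&&\text{in }C^{5/2}(|y|\ge\delta/2\sqrt\tau).
\end{align*}
We denote by $|\cdot|$ the sum of the norms of the components.

\begin{lemma}[Structure of the equations]\label{structure}
The slices solve
\begin{equation}\label{system}
\P X=\F(s,X)+\T(s,X,\D X,\D^2X).
\end{equation}
On the ball $\|X-\bar X\|\le2\ep$, $\F$ is holomorphic and
\begin{equation}\label{osc}
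|\F(s,X)-\F(s,\bar X)|\le C\ep^2,
\end{equation}
with $C$ independent of $\ep$ and $\delta$. The map $\T$ is a sum of terms which are linear or bilinear in $\D X$, or linear in $\D^2X$. Their coefficients are holomorphic on the same ball and bounded by $s^C$.
\end{lemma}

\begin{proof}
Differentiating \eqref{slice} gives \eqref{system} with
\begin{align*}
\F_1&=s^{3/4}(G:b-1),\\
\F_2&=2sb+s^2\big(\nabla^2\E_0+\vartheta_0\cdot\nabla\nabla^2\Phi\big)(0),\\
\F_3&=s^{9/4}\big(\nabla^3(\E_0-\Delta\Phi)+\vartheta_0\cdot\nabla\nabla^3\Phi\big),\\
\F_4&=s^{17/8}\big(\nabla^2\E_0+\vartheta_0\cdot\nabla\nabla^2\Phi\big),\\
\F_5&=\big(s^2\sqrt\tau(\vartheta_0,0)/\delta',\,0\big),\\
\F_6&=s^{9/4}\sqrt\tau\,\nabla_x^3\phi\big(t,\Xi+(\sqrt\tau y,0)\big).
\end{align*}
The map $\T$ collects the contributions of $\E_1$, of $\vartheta_1$, and of $\pa_s\eta=\D\vartheta$.

Let $A=1+|y|^2/L$. On the ball, \eqref{bar} and integration along rays give
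\begin{equation}\label{size}
\operatorname{Re}\Phi\asymp|\Phi|\asymp A,\quad|\nabla\Phi|\lesssim\Big(\frac AL\Big)^{1/2},\quad|\nabla^2\Phi|\lesssim\frac1L,\quad\|\nabla^3\Phi\|_{C^{5/2}}\lesssim\ep s^{-9/4}.
\end{equation}
In particular $\vartheta_0=O(s^{-5/4})$. Since $L\ge s/2$ for $|y|\le s^2$, we also have
$$LA\gtrsim s,\qquad L^{5/2}A^{3/2}\gtrsim s^{5/2},\qquad L^2A\gtrsim s^3\ \text{ for }|y|\ge s.$$

Let $Q=G\nabla\Phi\cdot\nabla\Phi/\Phi$. In $\nabla^3Q$ and $\nabla^4Q$, the terms containing only $\Phi,\nabla\Phi,\nabla^2\Phi$ are $O(L^{-5/2}A^{-3/2})$. The other terms contain a derivative of order at least three, multiplied by $O((LA)^{-1/2})$. Thus $\|\nabla^3Q\|_{C^1}\lesssim s^{-5/2}$. In the same way $|\nabla^2Q|\lesssim s^{-11/4}$ for $|y|\ge s$. Hence
$$\F_3=O(\ep^3+s^{-1/4}),\qquad\F_4=O(s^{-1/8}).$$
Next $\nabla^2Q(0)=2bGb/\Phi(0)$ and $2\beta sb=I+\mathsf b$ with $\mathsf b=O(\ep)$. The terms linear in $\mathsf b$ cancel in $\F_2$, and
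$$\F_2=\frac I{2\beta}+O(\ep^2+s^{-1/4}),\qquad\F_1=-s^{3/4}+O(s^{-1/4}).$$
Finally $\F_5$ and $\F_6$ are exponentially small, the latter because it is evaluated in the lateral zone. This proves \eqref{osc}.

An element $f$ of norm one satisfies the upper bounds in \eqref{size}, with $\ep$ replaced by $1$. Hence the second and third derivatives of $\E_1$ are bounded in the required norms, and the bound on $\T$ follows.
\end{proof}

\begin{lemma}[Linear dichotomy]\label{linear}
Let $\omega(s)=\omega(s_1)e^{-\mu(s-s_1)}$ with $\mu\ge0$ and $|\mu-1|\ge g>0$. If $s_1\ge s(g)$, then for $s\in[s_1,s_2]$
\begin{multline*}
\omega(s)\|U(s)\|\le C_0\Big(\omega(s_1)\|U(s_1)\|+\sup_{[s_1,s_2]}\omega|\P U|\Big)\\
+{\bf 1}_{\mu<1}\,e^{-g(s_2-s)}\omega(s_2)s_2^{1/2}|f(s_2,0)|,
\end{multline*}
where $C_0$ does not depend on $g,\mu,\ep,\delta$.
\end{lemma}

\begin{proof}
We integrate $\P_1$ forward if $\mu>1$ and backward if $\mu<1$. The source term contributes $C_gs_1^{-1/4}\sup\omega|\P_1U|$, which is admissible for $s_1$ large. All the other components are integrated forward, using only that $\omega$ is nonincreasing.

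The bounds for $\Xi$, $\eta$ and $s\nabla^2f(0)$ are immediate from $\P_5$ and $\P_2$. For $\nabla^3f$, we cut off in the region controlled by $\P_6$ and apply to $\P_3$ the Schauder estimate for the Ornstein--Uhlenbeck operator \cite{DL}. The damping $\frac12$ makes it uniform in time.

It remains to bound $L\nabla^2f$. For $|y|\le s$ we use $|\nabla^2f|\le|\nabla^2f(0)|+s\|\nabla^3f\|_{L^\infty}$. For $|y|\ge s$ we follow the characteristic of $\P_4$ back to the time $s'$ at which $|y|=s'$, or else to $s'=s_1$. Along it $L$ is constant and at most $s'$, so that $L\int_{s'}^\infty\sigma^{-17/8}d\sigma\lesssim1$.
\end{proof}

We now fix $\ep$ so small that $C_0C\ep\ll1$, and then $\delta$.

\subsection{Holomorphic extension}

The next lemma is stated in units where $\tau_2=1$. H\"older norms are taken in $(x,z)$, uniformly in time. The proof is in Appendix \ref{app}.

\begin{lemma}[Complex stability]\label{complex}
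Let $e\le\tau_1\le\ell^2\le\Theta$. Let $\hat\xi(z,t)$ and $\hat\phi(t,x,z)$ be defined for $t\in[t_1,t_2]$, $x\in B(x_0,\ell)\subset\R^l$ and $z\in D(z_1,\ell)$, holomorphic in $z$ and real for real $z$, with
\begin{gather*}
|D_z\hat\xi|\lesssim\ep,\qquad|D_z^2\hat\xi|+|\pa_t\hat\xi|\lesssim\tau^{-1/2},\\
|\hat\phi|\gtrsim\tau,\qquad|\nabla_{x,z}\hat\phi|\lesssim\tau^{-1/2}|\hat\phi|,\qquad\|\hat\phi\|_{C^{11/2}}\le\Theta.
\end{gather*}
Let $\varphi(t,x,z)=\phi(t,x+\hat\xi,z)$. Assume that:

{\rm(a)} $\hat\phi$ solves the equation of $\varphi$ up to an error of size $\e$ in $C^{7/2}$;

{\rm(b)} $\|\varphi-\hat\phi\|_{C^{11/2}}\le\e$ for real $z$;

{\rm(c)} either $\ell^2=\tau_1$, or $\varphi(t_1)$ extends to $D(z_1,\ell)$ with the bound {\rm(b)}.

\noindent There is $C_1$ such that, if $\e\le\Theta^{-3C_1}$ and $s_1+1\le s\le s_2$, then $\varphi(t,\cdot+\zeta',z)$ extends holomorphically to $z\in D(z_1,c\ell)$, $\zeta'\in\mathbb C^l$, $|\zeta'|<\Theta^{-C_1}$, and
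$$\|\varphi(t,\cdot+\zeta',z)-\hat\phi(t,\cdot,z)\|_{C^{11/2}(B(x_0,\ell/4))}\le\Theta^{C_1/2}(\e+|\zeta'|).$$
\end{lemma}

In our applications $\hat\phi(t,\cdot,z)$ has a critical point at $x=0$, at which the inverse of its Hessian is $O(s)$ with $s\le\Theta$. The implicit function theorem then gives a critical point $\zeta'(z,t)=O(\Theta^{C_1}\e)$ of $\varphi$, holomorphic in $z$ and real for real $z$. Thus $\xi=\hat\xi+\zeta'$. After halving $c$, the functions $\Phi$, $\xi$ and $\eta$ are holomorphic in $z$ and within $\Theta^C\e$ of their approximations. We refer to this as {\it recentering}.

\begin{lemma}[Initial boundary layer]\label{initial}
There is $\gamma>0$ such that, for $s$ large, $X$ is $\tau^{1/2-3\gamma}$-regular at $(0,s)$, and $\|X-\bar X\|\le\tau^\gamma$ on the corresponding polydisc.
\end{lemma}

\begin{proof}
Let $\sigma>0$ be small and $s_2=s$. In units where $\tau_2=1$, let $\tau_1=\ell^2=e^{\sigma s}$. Take $\hat\xi=\bar\xi$, and let $\hat\phi$ be the central slice, independent of $z$.

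Let $|x_0|\le e^{2\sigma s}$. By \eqref{size} and Lemma \ref{decay}, $w\ge e^{-C\sigma s}$ in the region under consideration, so each derivative of $\phi$ is $O(e^{C\sigma s})$ there. Interpolating with Lemma \ref{decay}, the hypotheses of Lemma \ref{complex} hold with $\Theta=e^{C\sigma s}$ and $\e=e^{-\gamma_0s/3}$, provided $\sigma$ is small. We apply the lemma and recenter.

For $|x|\ge e^{2\sigma s}$, Lemma \ref{central} and the Cauchy estimates show that $\nabla_x^i\phi$, $2\le i\le6$, varies by at most $C\ell/\sqrt{\tau_\star}\le e^{-\sigma s}$ under complex shifts of size $\ell$.

Altogether $\|X-\bar X\|\le e^{-\sigma s/2}$ on $D(0,c\ell)$, and any $\gamma<\sigma/6$ is suitable.
\end{proof}

From now on $\gamma<1/100$ is a fixed irrational number for which Lemma \ref{initial} holds, and
$$\theta=\tfrac12-\gamma.$$

\section{Growth of the boundary layer}

\subsection{The high order approximate solution}

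\begin{proposition}[From Taylor coefficients to slices]\label{extension}
There are $c,C_*>0$ with the following property. Let $z_0\in\R^k$, $s_1$ large, $s_2\ge s_1+1$, $J\ge3$, $r\ge\tau_1^\theta$ and $0<\lambda\le1/16$. Assume that $X$ is $r$-regular at $(z_0,s_1)$, and regular with some radius at $(z_0,s)$ for $s\in[s_1,s_2]$. Assume also that
\begin{gather}
\|X_0-\bar X\|+\sum_{j=1}^{J+2}r^j\|X_j\|\le\frac\ep2\quad\text{on }[s_1,s_2],\label{jets}\\
\e_0:=(8\lambda)^{J-1}+\exp\Big(-\frac{\lambda^2r^2}{16\tau_1}\Big)\le\tau_2^{C_*}.\label{small}
\end{gather}
Then for real $z_1$ with $|z_1-z_0|\le\lambda r/4$ and for $s\in[s_1+1,s_2]$, $X$ is $c\lambda r$-regular at $(z_1,s)$. On $D(z_1,c\lambda r)$ it is within $\tau_2^2$ of its Taylor polynomial $\hat X$ of order $J$ at $z_0$.
\end{proposition}

\begin{proof}
No constant below depends on $J$.

\step1{The error} The Taylor polynomial of order $J+2$ satisfies \eqref{size} on $D(z_0,r)$. On $D(z_0,r/2)$ its derivatives $\D,\D^2$ are $O(\tau^\gamma)$. There, the corresponding $\vartheta$ is bounded, and the right hand side of \eqref{slice} is $O(\tau^{-C})$ in $C^{7/2}$.

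The functions $\pa_s\hat\xi$ and $\pa_s\hat\Phi$ are the truncations at order $J$ of these right hand sides. Hence on $D(z_0,r/4)$ we have $|\pa_t\hat\xi|\lesssim\tau^{-1/2}$, and the error made by $(\hat\Phi,\hat\xi)$ in \eqref{slice} is $O(\tau^{-C})$. This error is $O(|z-z_0|^{J-1})$ at $z_0$. By the Schwarz lemma, it is $O(\tau_2^{-C}\e_0)$ on $D(z_0,2\lambda r)$.

At time $s_1$, $X-\hat X=O((2\lambda)^J)$ on that polydisc. We add to $\hat\xi$ the time independent function $(\xi-\hat\xi)(\cdot,t_1)$, which preserves these bounds and makes $\hat\xi=\xi$ at time $t_1$. Set $\hat\phi(t,x,z)=\tau\hat\Phi(s,x/\sqrt\tau,z)$ and $\varphi=\phi(t,x+\hat\xi,z)$.

For $\delta/2\le|x|\le\delta$ we are in the lateral zone. Before the correction of $\hat\xi$, the function $\varphi$ is holomorphic and bounded on $D(z_0,r)$ and has Taylor polynomial $\hat\phi$. So $\varphi-\hat\phi$ and its derivatives are $O(\tau_2^{-C}\e_0)$ on $D(z_0,\lambda r)$ in this zone.

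\step2{Real $z$} Let $\hat u$ be the function associated with $\hat\phi$, in the original coordinates. In the region $|x-\hat\xi|\le\delta$, $|z-z_0|\le\lambda r$, both $u$ and $\hat u$ are $O(\tau^{-1/(p-1)})$. Hence $v=u-\hat u$ satisfies
$$|\pa_tv-\Delta v|\le\frac C\tau|v|+\tau_2^{-C}\e_0.$$
It is $O(\tau_2^{-C}\e_0)$ at time $t_1$ and on $|x-\hat\xi|=\delta$, and $O(\tau_2^{-C})$ on $|z-z_0|=\lambda r$. We compare it with
$$\tau_2^{-C}\Big(\frac{\tau_1}\tau\Big)^{C}\Big[\e_0+\sum_ie^{\varkappa^2(t-t_1)-\varkappa\lambda r}\cosh\varkappa(z-z_0)_i\Big],\qquad\varkappa=\frac{\lambda r}{4\tau_1}.$$
This gives $|v|\le\tau_2^{-C}\e_0$ for $|z-z_0|\le\lambda r/2$. By the Schauder estimates, $\varphi-\hat\phi=O(\tau_2^{-C}\e_0)$ in $C^{11/2}$ for $|x|\le3\delta/4$ and $|z-z_0|\le3\lambda r/8$.

\step3{Complex $z$} For $|x_0|\le\delta/2$ we apply Lemma \ref{complex} with $\ell=\lambda r/8$ and $\Theta=\tau_2^{-C}$; note that $\ell^2\ge\tau_1$ by \eqref{small}. We recenter, and use step 1 in the lateral zone. The result is $\|X-\hat X\|\le\tau_2^{-C}\e_0\le\tau_2^2$ if $C_*$ is large. Regularity follows from \eqref{jets}.
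\end{proof}

\subsection{The order of the singularity}

In this subsection and the next, $X_j=(f_j,\Xi_j,\eta_j)$ are the Taylor components at $z_0=0$, and
$$e_j=\inf\{\mu\ge0:\ \|X_j(s)\|=O(e^{\mu s})\}.$$
Lemma \ref{initial} gives $e_j\le\theta j$.

\begin{proposition}[Quantization of the growth rates]\label{order}
There is $m\in\{3,4,\dots,\infty\}$ such that $e_j\le j/m$ for all $j\ge1$. If $m<\infty$, then $e_j<j/m$ for $j<m$, and for some nonzero homogeneous polynomial $P$ of degree $m$
\begin{equation}\label{active}
\tau f_m(s,0)\to P,\qquad\|X_m(s)\|\lesssim s^{1/2}/\tau.
\end{equation}
\end{proposition}

\begin{proof}
Expanding \eqref{system} gives $\P X_j=D\F(\bar X)X_j+H_j$, where $C_0\|D\F(\bar X)\|\le\frac12$ by \eqref{osc}. The source $H_j$ is a finite sum of terms bounded by
$$s^C\tau^{q/2}\prod_i\|X_{j_i}\|,\qquad j_i\ge1,\quad\sum j_i=j+q.$$
Here either $q\in\{1,2\}$, or $q=0$ and there are at least two factors. Let $e_j'$ be the maximum of $0$ and of the numbers $\sum e_{j_i}-q/2$. We call $j$ {\it active} if \eqref{active} holds with $j$ in place of $m$.

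\step1{Either $e_j\le e_j'$ or $j$ is active} Let $\mu>e_j'$, $\mu\ne1$. If $\mu>1$, Lemma \ref{linear} gives $X_j=O(e^{\mu s})$. If $\mu<1$, it gives
$$\sup_{[s_1,s_2]}e^{-\mu s}\|X_j\|\le C+2e^{-\mu s_2}s_2^{1/2}\|f_j(s_2,0)\|.$$
If the last term is bounded along a sequence $s_2\to\infty$, then again $X_j=O(e^{\mu s})$.

Otherwise that term tends to infinity, and $\|X_j\|\le3s^{1/2}\|f_j(0)\|$ for large $s$. The first component of the equation reads
$$(\pa_s-1)f_j(0)=\bar G:\nabla^2f_j(0)+O(|\bar\eta|\,\|X_j\|)+O(s^{-3/4}e^{\mu s}).$$
Its right hand side is $o(\|f_j(0)\|)$, so the logarithmic derivative of $\|f_j(0)\|$ tends to $1$. Integrating the second component of the equation then gives $s^2\|\nabla^2f_j(0)\|\lesssim s^{1/2}\|f_j(0)\|$. Thus $(\pa_s-1)f_j(0)=O(s^{-3/2}\|f_j(0)\|)$, and $j$ is active.

\step2{Iteration} Let $m$ be the smallest active index, and $m=\infty$ if there is none. An active index satisfies $1=e_j\le\theta j$, so $m\ge3$. By step 1, $e_j\le\max(e_j',j/m)$. The functions
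$$d_n(j)=\big((\theta-\tfrac1m)j-n\gamma\big)_+$$
are superadditive in $j$. We claim that $e_j\le j/m+d_n(j)$ for all $j$ and $n$. This holds for $n=0$. Assume it for $n$. The terms with $q\ge1$ then satisfy
$$\sum e_{j_i}-\frac q2\le\frac jm+d_n(j+q)+\frac qm-\frac q2\le\frac jm+d_{n+1}(j).$$
The terms with $q=0$ involve only lower indices, and satisfy the same bound by induction on $j$. This proves the claim, and $n\to\infty$ gives $e_j\le j/m$.

Finally, let $j<m<\infty$. The terms with $q\ge1$ are at most $j/m-q/6$. Induction on $j$ gives $e_j\le e_j'<j/m$.
\end{proof}

\subsection{Finite order}

\begin{proposition}[Polynomial free boundary]\label{finite}
If $m<\infty$, alternative {\rm(ii)} of Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
Let $a=(x',z')\in\Sigma\setminus\{0\}$ tend to $0$. Lemma \ref{central} shows that $z'\ne0$.

\step1{The slices near $z'$} Fix $\alpha>0$ small. Define $s_1,s_2,r,\lambda$ by
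$$|z'|=\tau_2^{1/m+\alpha},\qquad r=\tau_2^{1/m+\alpha/2}=\tau_1^{\theta-\gamma},\qquad\lambda=8\tau_2^{\alpha/2}.$$
Then $\lambda^2r^2/\tau_1$ is bounded below by a negative power of $\tau_2$. By Lemma \ref{initial} and Proposition \ref{order}, Proposition \ref{extension} applies with a large fixed $J$. We work from now on at time $s=s_2$. For real $|\zeta|\le s\sqrt\tau$, the Taylor expansion and Proposition \ref{order} give, for $\alpha$ small,
\begin{equation}\label{diff}
X(z'+\zeta)-X(\zeta)=X_m(z')+O(\tau^{m\alpha+c}),\qquad c>0.
\end{equation}
Moreover $\|X(z)-\bar X\|=o(1)$ for $|z|\le2|z'|$.

Put
$$\mathsf t'(y')=\frac{x'-\xi(z'+\sqrt\tau y')}{\sqrt\tau},\qquad\mathsf t(y')=-\frac{\xi(\sqrt\tau y')}{\sqrt\tau}.$$
By \eqref{near} and the convexity bound $|\nabla\Phi|\gtrsim|y|/s$, both $\mathsf t(0)$ and $\mathsf t'(0)$ are bounded. Since $\eta=o(1)$ and $\sqrt\tau=o(|z'|)$, we obtain $|x'|=o(|z'|)$.

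\step2{Comparison of the two points} Suppose that $|P(z')|\ge c|z'|^m$ along a sequence. Let $\mathsf a=P(z')/\tau$ and $\mathsf c=\mathsf t'(0)-\mathsf t(0)$. By \eqref{active} and \eqref{diff}, for $|Y|\le s$ and $\zeta=\sqrt\tau y'$,
\begin{gather*}
\Phi(y,z'+\zeta)-\Phi(y,\zeta)=\mathsf a+o(|\mathsf a|)\la y\ra^2,\\
\mathsf t'(y')-\mathsf t(y')=\mathsf c+O(s^{1/2}|\mathsf a||y'|).
\end{gather*}
Also $\nabla\Phi(y,\zeta)=y/(2\beta s)+o(\la y\ra^2/s)$ and $\mathsf t(y')=\mathsf t(0)+o(|y'|)$. Therefore
\begin{align*}
\frac{\phi(a+\sqrt\tau Y)-\phi(\sqrt\tau Y)}\tau&=\Phi(y+\mathsf t',z'+\zeta)-\Phi(y+\mathsf t,\zeta)\\
&=\mathsf a+\frac{\mathsf c\cdot(y+\bar{\mathsf t})}{2\beta s}+o\Big(|\mathsf a|+\frac{|\mathsf c|}s\Big)\la Y\ra^3,
\end{align*}
where $\bar{\mathsf t}=\frac12(\mathsf t(0)+\mathsf t'(0))$ is bounded. The affine function on the right has weighted $L^2$ norm $\asymp|\mathsf a|+|\mathsf c|/s\gtrsim\tau^{m\alpha}$, while the region $|Y|\ge s$ contributes $O(e^{-s^2/10})$. By \eqref{near}, $w_a-w$ is thus affine up to a relative error $o(1)$. This contradicts \eqref{twopoints}, and so $P(z')=o(|z'|^m)$.
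\end{proof}

\subsection{Infinite order}

We come to the main estimate. Fix an integer $M\ge4/\gamma$, and define $g>0$ by $2g=\operatorname{dist}(1,\frac\theta M\mathbb Z)$.

\begin{proposition}[Two point estimate of the Taylor coefficients]\label{twopoint}
There is $\lambda_0>0$ with the following property. Let $z_0\in\R^k$, $s_1$ large, $s_2>s_1$, and
$$\tau_1^{\theta-\gamma}\le h\le1,\qquad1\le J\le\tau_1^{-\gamma/10},\qquad\mu=\frac g{J+3}.$$
Assume that:

{\rm(a)} $X$ is $\tau^{\theta-\gamma}$-regular at $(z_0,s)$ for all $s\in[s_1,s_2]$;

{\rm(b)} $X$ is $h$-regular at $(z_0,s_1)$;

{\rm(c)} $\|X_j(s_2)\|\le\ep\big(e^{\mu(s_2-s_1)}/h\big)^j$ for $1\le j\le J+2$.

\noindent Then, with $\rho(s)=\lambda_0he^{-\mu(s-s_1)}$,
$$\sum_{j=1}^J\rho(s)^j\|X_j(s)\|\le\frac\ep6\qquad\text{on }[s_1,s_2].$$
\end{proposition}

\begin{proof}
\step1{The weights} Let $\varpi=\tau^\theta/(\lambda_0h)$, so that $\tau^\theta\le\varpi\le1$. For $\nu\in\frac1M\mathbb N$ with $0\le\nu\le J$, set
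$$\omega^\nu_j=\rho^j\varpi^{(j-\nu)_+},\qquad\mathsf n_j^\nu=\sup_{[s_1,s_2]}\omega_j^\nu\|X_j\|.$$
These weights satisfy
\begin{equation}\label{weights}
\omega^\nu_{i+j}\le\omega^\nu_i\omega^\nu_j,\qquad\omega^\nu_{j+1}\ge\tau^{\theta+\mu}\omega^\nu_j,\qquad\omega_j^{\nu+1/M}\le\tau^{-\theta/M}\omega_j^\nu.
\end{equation}
The decay rate of $\omega_j^\nu$ in $s$ is $\mu j+\theta(j-\nu)_+$. By the choice of $g$ and $\mu$, it is at distance at least $g$ from $1$, and it exceeds $1$ for $j\ge J+3$.

We prove by induction on $\nu$ that
\begin{equation}\label{ind}
\sum_{j\ge1}\mathsf n_j^\nu\le\frac\ep6.
\end{equation}
The case $\nu=J$ is the proposition. By (a) and \eqref{cauchy}, $\mathsf n_j^\nu\le\tau_1^{\gamma j-\theta\nu}$ whenever $\gamma j\ge\theta\nu$. This proves \eqref{ind} for $\nu=0$. It also shows that, for every $\nu$, the indices $j>J'=\lceil J/\gamma\rceil$ contribute $o(1)$ as $s_1\to\infty$.

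\step2{The transversal terms} If a holomorphic map is bounded by $A$ on the ball of center $X_0$ and radius $\ep$, its $q$-linear Taylor coefficient has norm at most $A(e/\ep)^q$. Together with the first inequality in \eqref{weights}, this bounds the weighted sum of the Taylor components in $z$ of its composition with $X$ by a geometric series.

Assume \eqref{ind} for $\nu$, and let $\nu'=\nu+1/M$. By the second inequality in \eqref{weights}, each derivative $\D$ acting on components of order $\le J'+2$ gains a factor $(J'+2)\tau^{\gamma-\mu}$. Every term of $\T$ contains such a derivative. Using the third inequality, and $\mu+\theta/M\le\gamma/4$, we get
\begin{equation}\label{Tsmall}
\sum_{j\le J'}\sup_{[s_1,s_2]}\omega_j^{\nu'}|\T_j|\le\tau_1^{\gamma/2}.
\end{equation}

\step3{Closing the estimate} For $0\le\varsigma\le1$ let $\mathsf N(\varsigma)=\sum_{j=1}^{J'}\varsigma^j\mathsf n_j^{\nu'}$. As long as $\mathsf N(\varsigma)\le\ep/6$, \eqref{osc} and the geometric series give
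$$\sum_{j=1}^{J'}\varsigma^j\sup\omega_j^{\nu'}|\F_j|\le C\ep\,\mathsf N(\varsigma),$$
where $\F_j$ now denotes the component of order $j$ in $z$. Apply Lemma \ref{linear} to each $X_j$ with the weight $\omega_j^{\nu'}$, and sum. By (b), the initial terms add up to at most $2\lambda_0\ep$. Terminal terms occur only for $j\le J+2$, and by (c) they add up to at most $2\lambda_0\ep$. With \eqref{Tsmall},
$$\mathsf N(\varsigma)\le C_0\big(4\lambda_0\ep+C\ep\,\mathsf N(\varsigma)+\tau_1^{\gamma/2}\big).$$
For $\lambda_0$ small this implies $\mathsf N(\varsigma)\le\ep/12$. Since $\mathsf N$ is continuous and $\mathsf N(0)=0$, the bound holds at $\varsigma=1$. Adding the indices $j>J'$ gives \eqref{ind} for $\nu'$.
\end{proof}

\begin{lemma}[Propagation to neighboring slices]\label{propagation}
There are $c_1,c_2\in(0,1)$ with the following property. In Proposition \ref{twopoint}, assume moreover that $\|X_0-\bar X\|\le\ep/4$ on $[s_1,s_2]$ and that $s_1+2\le c_2J\le s_2$. Then $X$ is $c_1h$-regular at $(z,s)$ for all real $z$ with $|z-z_0|\le c_1h$ and all $s\in[s_1+1,c_2J]$.
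\end{lemma}

\begin{proof}
For $s\le c_2J$ we have $\rho(s)\ge r:=\lambda_0h/3$. Apply Proposition \ref{extension} on $[s_1,c_2J]$, with order $J-2$ and $\lambda=1/16$. Since $h^2/\tau_1\ge\tau_1^{-4\gamma}\gg J$, we have $\e_0\le2^{4-J}$. Hence \eqref{small} holds if $c_2$ is small.
\end{proof}

The last lemma prevents the constants from deteriorating when Lemma \ref{propagation} is iterated.

\begin{lemma}[Improved bound on real slices]\label{real}
Let $z$ be real and $s_1$ large. Assume that $X$ is $\tau^{\theta-\gamma}$-regular at $(z,s)$ for $s\in[s_1,s_2]$, and that $\|X(s_1,z)-\bar X(s_1)\|\le\tau_1^\gamma$. Then $\|X(s,z)-\bar X(s)\|\le\ep/4$ on $[s_1,s_2-3]$.
\end{lemma}

\begin{proof}
By \eqref{cauchy}, the term $\T$ is $O(\tau^\gamma)$ at $z$ and at $0$. By \eqref{osc}, $|\P(X-\bar X)|\le C\ep^2$. Lemma \ref{linear} with $\mu=0$ and $g=1$ gives the bound $C_0(\tau_1^\gamma+C\ep^2)+\ep e^{-(s_2-s)}$.
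\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
The two alternatives exclude each other. By Proposition \ref{finite}, it remains to prove (i) when $m=\infty$, that is when $e_j=0$ for all $j$.

\step1{Setting of the induction} Let $S_0$ be large, and
$$S_{n+1}=e^{\gamma S_n/20},\qquad h_0=\tfrac14e^{-(\theta-2\gamma)S_0},\qquad h_n=c_1^nh_0.$$
If $S_0$ is large enough, then $S_n\ge S_0c_1^{-n}$ and $h_{n+1}\ge e^{-(\theta-\gamma)S_n}$ for all $n$. Let $I=\{z\in\R^k:|z|\le h_0\}$. We prove the following statement by induction.

\smallskip
$(H_n)$ For all $z\in I$, $X$ is $\tau^{\theta-\gamma}$-regular at $(z,s)$ for $S_0\le s\le S_n+1$, and $h_n$-regular at $(z,S_n)$.
\smallskip

Lemma \ref{initial} gives $(H_0)$, as well as $\|X-\bar X\|\le e^{-\gamma S_0}$ on $I$ at time $S_0$. Assume $(H_n)$. We say that $z\in I$ {\it survives until $S$} if $X$ is $h_{n+1}$-regular at $(z,s)$ for all $s\in[S_n+1,S]$.

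\step2{The central slice} Take $z_0=0$, $s_1=S_n$, $h=h_n$ and $J=\lfloor e^{\gamma S_n/10}\rfloor$. In Proposition \ref{twopoint}, (a) holds for every $s_2$ by Lemma \ref{initial}, and (b) holds by $(H_n)$. Since $e_j=0$ for $j\le J+2$, (c) holds for $s_2$ large. By Lemma \ref{propagation}, all $z\in I$ with $|z|\le h_{n+1}$ survive until $c_2J$.

\step3{The chain} Suppose that $z_0\in I$ survives until $S$, where $S_{n+1}\le S\le e^{\gamma S_n/10}$. Together with $(H_n)$, this shows that $X$ is $\tau^{\theta-\gamma}$-regular at $z_0$ on $[S_0,S]$. Lemma \ref{real}, applied from the time $S_0$, gives $\|X-\bar X\|\le\ep/4$ at $z_0$ on $[S_0,S-3]$.

Take $s_1=S_n$, $s_2=S-3$, $h=h_n$ and $J=\lfloor c_3S\rfloor$. If the constant $c_3$ is small, then $e^{\mu(s_2-s_1)}\ge1/c_1$, so (c) follows from \eqref{cauchy} with the radius $h_{n+1}=c_1h_n$. By Lemma \ref{propagation}, all $z\in I$ with $|z-z_0|\le h_{n+1}$ survive until $c_4S$, where $c_4=c_2c_3/2$.

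Every point of $I$ is reached from $0$ in at most $c_1^{-n-1}+1$ such steps. It therefore survives until the time
$$\exp\Big(\frac{\gamma S_n}{10}-Cc_1^{-n}\Big)\ge S_{n+1}+1,$$
where the inequality uses $S_n\ge S_0c_1^{-n}$ with $S_0$ large. In particular the condition $S\ge S_{n+1}$ holds along the whole chain. This proves $(H_{n+1})$.

\step4{The singular manifold} We have shown that, for all $z\in I$ and $s\in[S_n+1,S_{n+1}+1]$, $X$ is $h_{n+1}$-regular at $(z,s)$. This radius is $\tau^{o(1)}$ as $s\to\infty$. Since $\pa_s\xi=\sqrt\tau\vartheta$, and $\vartheta$ is bounded on the polydisc of half that radius, the Cauchy estimates give $|D_z^j\pa_s\xi|\le C_j\tau^{1/4}$ on $I$. Hence $\xi(\cdot,t)$ converges in $C^\infty(I)$ to a function $\xi^*$. Moreover $\xi^*(0)=0$ and $D\xi^*(0)=\lim\bar\eta=0$.

As $\phi(t,\xi,z)\le2\tau$, the graph of $\xi^*$ is contained in $\Sigma$. By \eqref{size},
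$$\phi(t,x,z)\gtrsim\frac{|x-\xi|^2}{|\log|x-\xi||}\qquad\text{for }z\in I,\ |x-\xi|\le\delta.$$
So $\Sigma$ has no other point in $\{|x|<\delta/2,\ |z|<h_0\}$. This is (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $k=1$, then $P=cz^m$ with $c\neq0$, and (ii) says that the point is isolated. This is item 1.

In item 2, every point of $\Sigma$ is isolated or has a neighborhood in which $\Sigma$ is a smooth open arc. The conclusion follows from the compactness of $\Sigma$.

For item 3, let $Z$ be the set of points of rank $l$ at which (ii) holds. At each point of $Z$, the tangent cone of $Z$ is a proper subset of a $k$-plane. Hence $Z$ is covered by countably many Lipschitz $k$-graphs \cite[Chapter 15]{Ma}. By the theorems of Lebesgue and Rademacher, a subset of such a graph has a full $k$-plane as tangent cone at $\mathcal H^k$ almost all of its points. Thus $\mathcal H^k(Z)=0$.
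\end{proof}

\appendix
\section{Proof of Lemma \ref{complex}}\label{app}

\step1{Deformation} Let $Q_r$ be the real set $B(x_0,r\ell)\times\{|z-z_1|<r\ell\}$, and let $Q$ be a smooth domain between $Q_{3/4}$ and $Q_1$. Let $\chi$ and $\tilde\chi$ be cut off functions at scale $\ell$, with $\chi=1$ on $Q_{1/3}$, $\chi$ supported in $Q_{1/2}$, $\tilde\chi=1$ on $Q_{1/2}$, and $\tilde\chi$ supported in $Q_{3/4}$. Let $\varsigma$ be a smooth function of $s-s_1$ which vanishes at $0$ and equals $1$ beyond $1/2$. For $|\zeta|<c\ell$ and $|\zeta'|<\Theta^{-C_1}$ put
$$\Psi(x,z)=(x+\zeta'\chi\varsigma,\ z+\zeta\chi).$$
In the case $\ell^2=\tau_1$, replace $\zeta\chi$ by $\zeta\chi\varsigma$, here and below.

For real $(\zeta',\zeta)$, the function $\varphi\circ\Psi$ solves a semilinear parabolic Dirichlet problem in $Q$, whose boundary values $\varphi$ do not depend on the parameters. Its coefficients extend holomorphically to complex parameters, because $\hat\xi$ does, and so does its initial value by (c). The principal part is $\Delta+O(\ep+c)\nabla^2$, and the first order coefficients are $O(\tau^{-1/2})$.

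\step2{Solving the deformed problem} The function
$$\tilde\phi=\hat\phi(t,x,z+\zeta\chi)+(1-\tilde\chi)(\varphi-\hat\phi)$$
has the right boundary values. By (a), (b) and (c), it satisfies the equation and the initial condition up to errors $O(\Theta^C(\e+|\zeta'|))$, in $C^{7/2}$ and $C^{11/2}$ respectively.

Look for the solution as $\tilde\phi+v$. As long as $|v|+|\nabla v|$ is smaller than a fixed constant, the bounds on $\hat\phi$ give
$$\pa_tv=\operatorname{div}(A\nabla v)+O(\tau^{-1/2})\nabla v+O(\tau^{-1})v+O\big(\Theta^C(\e+|\zeta'|)\big),$$
with $A=I+O(\ep+c)$. The energy inequality yields $\|v\|_{L^2}\le\Theta^C(\e+|\zeta'|)$, since $\int dt/\tau\le\log\Theta$. Parabolic $L^q$ estimates on unit cylinders, which hold for small complex perturbations of the Laplacian, give the same bound in $C^1$. The exponent $C$ does not depend on $C_1$. For $C_1$ large the bootstrap closes, and $v$ exists on $[t_1,t_2]$. Interior Schauder estimates then give $\|v\|_{C^{11/2}(Q_{1/4})}\le\Theta^{C_1/2}(\e+|\zeta'|)$ for $s\ge s_1+1$.

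\step3{Identification} The solution depends holomorphically on $(\zeta',\zeta)$, as a locally uniform limit of Picard iterates on successive short time intervals. For real parameters it equals $\varphi\circ\Psi$ by uniqueness. On $Q_{1/4}$ and for $s\ge s_1+1$, this is $\varphi(t,x+\zeta',z+\zeta)$. Its value at $z=z_1$ is the required extension. \qed

\end{document}
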